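\documentclass[11pt,letterpaper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{introthm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newcommand{\SM}{\operatorname{SM}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\ind}{\mathbf 1}
\title{A $2.45^n$ upper bound on the number of stable matchings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $\SM(n)$ be the largest number of stable matchings that $n$ men and $n$ women can have. Ghorbani and Mnich (2026) recently showed that $\SM(n)<2.81^n$, while the best known constructions grow with base $2.28$.

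We show that $\SM(n)<6^{n/2}<2.45^n$, which removes about two thirds of the gap between the two bases. The result follows from a bound in terms of the numbers of stable partners, and this bound is sharp for instances in which nobody has more than four. The proof has two new ingredients. The first is an induction that deletes a pair gradually, by lowering a weight attached to it. The second is an inequality relating the moments at which two future partners first force each other to move. No computer verification is needed.
\end{abstract}

\section{Introduction}\label{sec:intro}
In an \emph{instance} of the stable matching problem there are $n\ge1$ men and $n$ women, and every person orders all people of the other sex by strict preference. A \emph{matching} is a set of $n$ disjoint man--woman pairs. It is \emph{blocked} by a man and a woman who both like each other better than their partners, and it is \emph{stable} if no pair blocks it. By the theorem of Gale and Shapley~\cite{GS}, a stable matching always exists.

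We write $s(I)$ for the number of stable matchings of an instance $I$, and $\SM(n)$ for its largest value on instances of size $n$. Knuth~\cite{Knuth} asked in 1976 how $\SM(n)$ grows, and the question reappears among the open problems of Gusfield and Irving~\cite{GI}. The answer also governs the worst-case cost of listing all stable matchings, which can be done in time $O(n^2+n\,s(I))$~\cite{Gusfield}.

\paragraph{Lower bounds.}
For $n$ a power of two, a doubling construction of Irving and Leather~\cite{IL} has $\Omega(2.28^n)$ stable matchings. Thurber~\cite{Thurber} reached the same base for every $n$, at the cost of a polynomial factor.

\paragraph{Upper bounds.}
The first exponential bound, $2^{17n}$ for large $n$, is due to Karlin, Oveis Gharan, and Weber~\cite{KGW}. Palmer and P\'alv\"olgyi~\cite{PP} introduced an entropy argument and stated the bound $3.55^n+O(1)$. Kawarabayashi, Wada, and Yoneda~\cite{KWY} report that the last numerical step of that argument gives a base near $4.01$ instead, and they refine the method to obtain $\SM(n)<2.999^n$. The strongest previous result that we know of is that of Ghorbani and Mnich~\cite{GM}. They prove $\SM(n)<2.81^n$ by a branching argument whose weights are found and checked by computer.

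\paragraph{Main contribution.}
We lower the base to $\sqrt6<2.45$. As in~\cite{GM}, we obtain a bound for each individual instance. Two people are \emph{stable partners} if some stable matching pairs them. Define
\begin{equation}\label{eq:h}
 h_1=\frac12\ln2,\qquad h_2=\frac14\ln\frac74,\qquad h_3=\frac14\ln\frac{10}7,\qquad
 h_r=\frac{5.76}{(2r+1)(2r+3)}\quad(r\ge4).
\end{equation}

\begin{introthm}\label{thm:main}
Let $I$ be an instance with $n$ men and $n$ women, in which person $u$ has $D_u$ stable partners. With the numbers $h_r$ from \eqref{eq:h},
\[
 s(I)\le\exp\left(\frac12\sum_u\sum_{r=1}^{D_u-1}h_r\right),
\]
where $u$ runs over all $2n$ people. Consequently,
\[
 \SM(n)<\bigl(10^{1/4}e^{0.32}\bigr)^n<6^{n/2}<2.45^n .
\]
\end{introthm}

The main theorem of~\cite{GM} has the same form, and every one of its weights is larger than the corresponding $h_r$. Theorem~\ref{thm:main} therefore strengthens it instance by instance. The true growth rate of $\SM(n)$ remains open.

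\paragraph{Consequences of Theorem~\ref{thm:main}.}
When there are few stable partners, the theorem gives the exact maximum.

\begin{corollary}\label{cor:sharp}
Let $D\in\{2,3,4\}$. If nobody has more than $D$ stable partners, then $s(I)\le(3D-2)^{n/4}$. Equality is attained whenever $4$ divides $n$.
\end{corollary}
\begin{proof}
The bound holds because $h_1+\dots+h_{D-1}=\frac14\ln(3D-2)$. For equality we truncate the four-couple instance of~\cite{Knuth,IL}. Number each sex by $0,1,2,3$, and let the level of the pair $(i,j)$ be the bitwise sum $i\oplus j$. Men prefer lower levels. Women begin their lists with the levels $D-1,\dots,0$, in this order. The matching at level $D-1$ is woman-optimal, so no stable pair has a higher level. Any two consecutive levels below $D$ form two $4$-cycles, and the four matchings they contain are stable. This gives $3D-2$ stable matchings. Now take $n/4$ copies, with everybody ranking their own copy first.
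\end{proof}

A reduction of Dean and Munshi~\cite{DM} embeds the stable matchings of a roommates instance on $n$ people into those of an instance with $n$ men and $n$ women; see~\cite{KGW}. Also, if $\SM(k)\le c^k$ for all $k$, then Kavitha's algorithm~\cite{Kavitha} solves the popular roommates problem in time $O^*((c+2\sqrt c)^n)$. Both applications are noted in~\cite{GM,KWY}, and our base improves them as follows.

\begin{corollary}
A roommates instance on $n$ people with strict preferences has fewer than $2.45^n$ stable matchings. Whether it has a popular matching can be decided in time $O(5.58^n)$.
\end{corollary}

\subsection{Related works}
\paragraph{Potentials and supports.}
Our starting point is the framework of Ghorbani and Mnich~\cite{GM}. From it we take a potential with one bounded term for each person, branching on the pairs of the first matching, and a double count that sums the losses over all these pairs. Supports, and the fact that a person's $r$th support has size at least $r+1$, are used in both~\cite{GM} and~\cite{KWY}. Both papers also offset a second support of size three against a first support of size three, and Section~\ref{sec:small} adapts this idea. Their further gains come from supports of bounded size, whereas ours come from supports of every size.

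\paragraph{Weighted counting.}
Strengthening a counting statement by weights in order to carry an induction is a familiar device. Kahn~\cite{Kahn} used it, together with entropy, to count antichains in graded posets under a degree condition. The expression in Corollary~\ref{cor:sharp} has the form of his bound for degree two. Rotation posets need not be graded, and we do not use his theorem.

\subsection{Overview of the proof}
The stable matchings of an instance form a lattice, and this is the only structural result that we quote. We prove a bound for every interval $L$ of the lattice. The pairs of the least matching $\mu^-$ of $L$ are called \emph{labels}, and $[u]$ is the label containing person $u$. The \emph{degree} $d_u$ is one less than the number of partners that $u$ has in $L$.

\paragraph{The weighted potential.}
Give each label $v$ a weight $x_v\in[0,1]$, and put
\begin{equation}\label{eq:ZPhi}
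 Z(L,x)=\sum_{\mu\in L}\ \prod_{v\in\mu\cap\mu^-}x_v,
 \qquad
 \Phi_h(L,x)=\prod_u N_{d_u}\bigl(x_{[u]}\bigr)^{1/2}.
\end{equation}
The functions $N_d$ are built from a sequence $h=(h_r)_{r\ge1}$ in Lemma~\ref{lem:N}. We have $N_0(x)=x$, and for $d\ge1$ the value $N_d(x)$ falls from $e^{h_1+\dots+h_d}$ to $e^{h_1+\dots+h_{d-1}}$ as $x$ falls from $1$ to $0$. Lowering $x_v$ thus deletes the pair $v$ gradually. The conditions that we need on $h$ are listed in Definition~\ref{def:adm}. Following~\cite{GM}, we call a sequence that meets them \emph{admissible}, although our conditions are different.

\begin{introthm}\label{thm:potential}
If $h$ is admissible, then $Z(L,x)\le\Phi_h(L,x)$ for every interval $L$ and all weights $x_v\in[0,1]$.
\end{introthm}

\begin{introthm}\label{thm:weights}
The sequence \eqref{eq:h} is admissible, and its sum is $\frac14\ln10+0.32<\frac12\ln6$.
\end{introthm}

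Theorem~\ref{thm:main} follows by setting all weights equal to one.

\paragraph{Branch losses.}
To prove Theorem~\ref{thm:potential}, we look at weights that maximize $Z/\Phi_h$. At such a point, differentiation gives a lower bound on the share of $Z$ coming from matchings that contain a given label, and induction gives an upper bound. We multiply these bounds over the labels. They are incompatible if the supports are large enough on average. Here the $r$th \emph{support} of $u$ is the set of labels that must be broken before $u$ can move $r$ places along their list of partners.

\paragraph{Entry times.}
Suppose that a man $m$ and a woman $w$ are matched somewhere in $L$, but not in $\mu^-$. Let $a$ be the least number of moves of $m$ that forces $w$ to leave her first partner. Define $b$ in the same way with the roles reversed. We show in Lemma~\ref{lem:pair} that at least $a+b$ labels must be broken before $m$ and $w$ can be matched. Hence either this support is large, or one of the two people enters the other's support long before they meet. In the second case that person enlarges all the supports in between. Weighing the two cases against each other lets us replace $r+1$ by about $1.39\,r$, in a suitable average sense.

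\paragraph{Organization.}
Section~\ref{sec:intervals} collects the facts about intervals. In Section~\ref{sec:potential} we construct the potential and reduce Theorem~\ref{thm:potential} to the branching criterion \eqref{eq:BC}. Section~\ref{sec:supports} proves the criterion apart from an estimate for the first three ranks, which is the subject of Section~\ref{sec:small}. Section~\ref{sec:weights} proves Theorem~\ref{thm:weights}.

\section{Stable partners and intervals}\label{sec:intervals}
Fix an instance $I$, and write $\mu(u)$ for the partner of person $u$ in a matching $\mu$. We first describe how the positions of two stable partners are linked. We then introduce supports and the smaller intervals used in the induction.

\subsection{The lattice and ranks}
Read each man's list from best to worst, and each woman's list from worst to best. The words \emph{earlier} and \emph{later} refer to these orders.

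\begin{lemma}[{Conway; see~\cite{Knuth} and~\cite[Section~1.3]{GI}}]\label{lem:lattice}
Let $\mu$ and $\nu$ be stable matchings. Assigning to every person $u$ the earlier of $\mu(u)$ and $\nu(u)$ defines a stable matching $\mu\wedge\nu$. Assigning the later one defines a stable matching $\mu\vee\nu$.
\end{lemma}

Write $\mu\le\nu$ if $\mu\wedge\nu=\mu$. An \emph{interval} is a set $L=\{\mu:\mu^-\le\mu\le\mu^+\}$ of stable matchings, where $\mu^-\le\mu^+$ are stable. It is closed under $\wedge$ and $\vee$. All the notation below refers to a given interval $L$.

List the partners that $u$ has in the matchings of $L$ as $u_0,u_1,\dots,u_{d_u}$, from earliest to latest. The \emph{rank} of $u$ in $\mu\in L$ is the index $k_u(\mu)$ of $\mu(u)$ in this list. Thus $\mu\le\nu$ means that $k_u(\mu)\le k_u(\nu)$ for every $u$, and $\wedge$ and $\vee$ act on ranks as minimum and maximum. The set of all stable matchings is an interval, with $d_u=D_u-1$.

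\begin{lemma}\label{lem:sign}
Suppose that $w=u_i$ and $u=w_j$. Then every $\mu\in L$ satisfies
\[
 \sgn\bigl(k_u(\mu)-i\bigr)=\sgn\bigl(k_w(\mu)-j\bigr).
\]
\end{lemma}
\begin{proof}
Choose $\nu\in L$ containing the pair $\{u,w\}$. The inequality $k_u(\mu)\le i$ holds exactly when $\mu\vee\nu$ contains this pair, and the same is true of $k_w(\mu)\le j$. Likewise, each of $k_u(\mu)\ge i$ and $k_w(\mu)\ge j$ holds exactly when $\mu\wedge\nu$ contains the pair.
\end{proof}

\subsection{Intervals obtained by keeping or deleting a pair}
For $0\le r\le d_u$, let $\mu_{u,r}$ be the meet of all matchings of $L$ that contain $\{u,u_r\}$. It contains this pair too. If $k_u(\mu)\ge r$, then so does $\mu\wedge\mu_{u,r}$. Therefore
\begin{equation}\label{eq:least}
 k_u(\mu)\ge r\quad\Longleftrightarrow\quad\mu_{u,r}\le\mu
 \qquad(\mu\in L).
\end{equation}
Recall that the labels are the pairs of $\mu^-$. Define the \emph{support} and its size by
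\[
 S(u,r)=\mu^-\setminus\mu_{u,r},\qquad t_{u,r}=|S(u,r)| .
\]
So $[w]\in S(u,r)$ if and only if $w$ has positive rank in $\mu_{u,r}$. By \eqref{eq:least},
\[
 \varnothing=S(u,0)\subseteq S(u,1)\subseteq\dots\subseteq S(u,d_u).
\]
A label is \emph{active} if it is not in $\mu^+$, or equivalently, if its members have positive degree. Let $V$ be the set of active labels. Every support is a subset of $V$.

An \emph{occurrence} of \emph{rank} $r$ is a pair $(u,r)$ with $1\le r\le d_u$. If $w=u_i$ with $i\ge1$, then $u=w_j$ for a unique $j\ge1$, and we call the occurrences $(u,i)$ and $(w,j)$ \emph{mates}. Every occurrence has exactly one mate. Mates have the same support, since $\mu_{u,i}=\mu_{w,j}$.

\begin{lemma}\label{lem:split}
For $v\in V$, let $L_v=\{\mu\in L:v\in\mu\}$. Both $L_v$ and $L\setminus L_v$ are intervals, and the least element of $L_v$ is $\mu^-$. The degree of a person $u$ in $L_v$ is the largest $r\le d_u$ with $v\notin S(u,r)$.
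\end{lemma}
\begin{proof}
Let $w\in v$. The set $L_v=\{\mu\in L:k_w(\mu)=0\}$ contains $\mu^-$, is closed downwards in $L$, and is closed under $\vee$. Hence it is an interval. By \eqref{eq:least}, its complement is the interval from $\mu_{w,1}$ to $\mu^+$. Since $L_v$ is closed downwards, $u_r$ is a partner of $u$ in $L_v$ exactly when $\mu_{u,r}\in L_v$, that is, when $v\notin S(u,r)$.
\end{proof}

\section{Building the weighted potential}\label{sec:potential}
We now state the conditions on $h$ and construct the functions $N_d$ in \eqref{eq:ZPhi}. We then show that a single inequality, summed over the active labels, is enough for the induction.

\subsection{Admissible sequences}
Given $h_1>h_2>\dots>0$, put $h_0=\infty$ and
\[
 \tau_1=2,\qquad\tau_2=\tau_3=4,\qquad
 \tau_r=\frac1{h_r}-\frac1{h_{r-1}}\quad(r\ge4).
\]
One should think of $\tau_r$ as the average size that we require of a support of rank $r$.

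\begin{definition}\label{def:adm}
A sequence $h_1>h_2>\dots>0$ is \emph{admissible} if there is a convex nonincreasing function $B\colon[1,\infty)\to\mathbb R$ for which the following hold, with $\beta_r=B(r)-B(r+1)$.
\begin{itemize}
\item[(H1)] The terms $h_1,h_2,h_3$ are those in \eqref{eq:h}.
\item[(H2)] The function $B$ is affine on $[1,4]$, and $\frac32\beta_1\le h_3$.
\item[(H3)] For all integers $r\ge4$ and $t\ge r+1$, and for $\eta\in\{h_r,h_{r-1}\}$,
\[
 (t-\tau_r)\eta\ \ge\ \beta_r(t-r-1)+B(r)-B(t/2).
\]
\end{itemize}
\end{definition}

The inequality in (H3) is affine in $\eta$, so it extends to all $\eta\in[h_r,h_{r-1}]$. Until the end of Section~\ref{sec:small}, we fix an admissible sequence and a corresponding function $B$.

\begin{lemma}\label{lem:N}
There are continuous nondecreasing functions $N_0,N_1,\dots$ on $[0,1]$, positive and differentiable on $(0,1]$, with $N_0(x)=x$ and the following properties. Put $\eta_r(x)=\ln\bigl(N_r(x)/N_{r-1}(x)\bigr)$. For $r\ge1$ and $0<x\le1$:
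\begin{itemize}
\item[\rm(i)] $N_r(0)=N_{r-1}(1)$ and $N_r(1)=e^{h_1+\dots+h_r}$;
\item[\rm(ii)] $h_r\le\eta_r(x)\le h_{r-1}$;
\item[\rm(iii)] $xN_r'(x)/N_r(x)\ge\exp\bigl(-\sum_{j=1}^r\tau_j\eta_j(x)\bigr)$;
\item[\rm(iv)] $\eta_1(x)-\eta_2(x)\ge\frac14\ln\frac{16}7$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $f_r(\sigma)=e^{\sigma h_r}+e^{-\sigma h_{r-1}}$. We first find $\sigma_r\in(0,\tau_r]$ with $f_r(\sigma_r)=2$. For $r=1,2,3$ take $\sigma_r=\tau_r$; the sums are $2+0$, $\frac74+\frac14$ and $\frac{10}7+\frac47$. For $r\ge4$, put $\theta=h_r/h_{r-1}\in(0,1)$, so that
\[
 f_r(\tau_r)=e^{1-\theta}+e^{1-1/\theta}.
\]
The right-hand side equals $2$ at $\theta=1$. Its derivative in $\theta$ is nonpositive on $(0,1]$, because $2\ln(1/\theta)\le1/\theta-\theta$ there. Hence $f_r(\tau_r)\ge2$. As $f_r(0)=2$ and $f_r'(0)<0$, the required $\sigma_r$ exists.

Define the functions recursively by
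\begin{equation}\label{eq:N}
 N_r(x)^{\sigma_r}=N_{r-1}(x)^{\sigma_r}+N_{r-1}(1)^{\sigma_r}-N_{r-1}(0)^{\sigma_r}.
\end{equation}
They have the stated regularity, and $N_r(0)=N_{r-1}(1)$. Suppose that $N_{r-1}(0)/N_{r-1}(1)=e^{-h_{r-1}}$, which is true for $r=1$. Then
\[
 \bigl(N_r(1)/N_{r-1}(1)\bigr)^{\sigma_r}=2-e^{-\sigma_rh_{r-1}}=e^{\sigma_rh_r},
\]
so $N_r(0)/N_r(1)=e^{-h_r}$. This proves (i) by induction.

By \eqref{eq:N}, $e^{\sigma_r\eta_r}-1$ is a positive constant times $N_{r-1}^{-\sigma_r}$. Thus $\eta_r$ is nonincreasing. It equals $h_r$ at $x=1$ and tends to $h_{r-1}$ as $x\to0$, which gives (ii).

Differentiating \eqref{eq:N} gives $N_r'/N_r=e^{-\sigma_r\eta_r}N_{r-1}'/N_{r-1}$. Since $xN_0'/N_0=1$ and $\sigma_j\le\tau_j$, we obtain (iii).

Finally, with $z=x^2$ we have $N_1^2=1+z$ and $N_2^4=(1+z)^2+3$. Therefore
\[
 e^{4(\eta_1-\eta_2)}=\frac{(1+z)^4}{z^2}\cdot\frac1{(1+z)^2+3}\ge\frac{16}7 .\qedhere
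\]
\end{proof}

\subsection{Labels and branch losses}
Define $Z$ and $\Phi=\Phi_h$ by \eqref{eq:ZPhi}. When all weights are positive, the \emph{loss} and the \emph{cost} of an active label $v$ are
\[
 q_v=\ln\frac{\Phi(L,x)}{\Phi(L_v,x)},
 \qquad
 c_v=-\ln\Bigl(x_v\frac{\partial}{\partial x_v}\ln\Phi(L,x)\Bigr).
\]
The loss is defined because $L$ and $L_v$ have the same labels. The cost is finite by Lemma~\ref{lem:N}(iii).

\begin{proposition}\label{prop:BC}
For every interval $L$ and all weights $x_v\in(0,1]$,
\begin{equation}\label{eq:BC}\tag{BC}
 \sum_{v\in V}c_v\le\sum_{v\in V}q_v .
\end{equation}
\end{proposition}

The proof is in Section~\ref{sec:BC}. We first derive the theorems from it.

\begin{proof}[\bfseries Proof of Theorem~\ref{thm:potential} assuming Proposition~\ref{prop:BC}]
We use induction on $|L|$. An inactive label $v$ contributes the factor $x_v$ to both $Z$ and $\Phi$, so we may assume that inactive labels have weight one. If $|L|=1$, both sides are then equal to one.

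Let $|L|>1$, so that $V\ne\varnothing$. On the cube $[0,1]^V$ the function $\Phi$ is continuous and at least one. Choose a point $x$ of the cube that maximizes $Z/\Phi$, and suppose for a contradiction that $Z(L,x)>\Phi(L,x)$.

\emph{Case 1. Some $v\in V$ has $x_v=0$.}
Let $\nu$ be the least element of $L'=L\setminus L_v$. Define weights $x'$ on the pairs of $\nu$ by keeping the weights on $\nu\cap\mu^-$ and giving weight one to the other pairs. Every $\mu\in L'$ has $\mu\cap\mu^-\subseteq\nu$, so $Z(L,x)=Z(L',x')$.

Let $d_u'$ be the degree of $u$ in $L'$, and note that $N_{r-1}\le N_r$ for all $r\ge1$. If $k_u(\nu)=0$, then $u$ keeps the same weight and $d_u'\le d_u$, so the factor of $u$ does not increase. If $k_u(\nu)\ge1$, then $d_u'\le d_u-1$, and
\[
 N_{d_u'}(1)\le N_{d_u-1}(1)=N_{d_u}(0)\le N_{d_u}(x_{[u]}).
\]
By induction, $Z(L,x)\le\Phi(L',x')\le\Phi(L,x)$, a contradiction.

\emph{Case 2. All weights are positive.}
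Fix $v\in V$. Lowering $x_v$ keeps us in the cube, so it cannot increase $Z/\Phi$. Hence $\partial\ln Z/\partial x_v\ge\partial\ln\Phi/\partial x_v$, also when $x_v=1$. Since $x_v\,\partial Z(L,x)/\partial x_v=Z(L_v,x)$, we get
\[
 e^{-c_v}\le\frac{Z(L_v,x)}{Z(L,x)}<\frac{\Phi(L_v,x)}{\Phi(L,x)}=e^{-q_v}.
\]
The strict inequality uses the induction hypothesis for $L_v$ and our assumption on $L$. Thus $c_v>q_v$ for every $v\in V$, contrary to \eqref{eq:BC}.
\end{proof}

\begin{proof}[\bfseries Proof of Theorem~\ref{thm:main} assuming Theorems~\ref{thm:potential} and~\ref{thm:weights}]
Apply Theorem~\ref{thm:potential} to the sequence \eqref{eq:h}, the interval of all stable matchings, and weights equal to one. Then $Z=s(I)$, and Lemma~\ref{lem:N}(i) turns $\Phi$ into the first bound of Theorem~\ref{thm:main}. By Theorem~\ref{thm:weights}, each of its $2n$ inner sums is less than $\frac14\ln10+0.32<\frac12\ln6$. This gives the second bound.
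\end{proof}

\section{Supports and entry times}\label{sec:supports}
Fix an interval $L$ and positive weights $x$, and abbreviate $\eta_{u,r}=\eta_r(x_{[u]})$. A sum over $(u,r)$ runs over all occurrences of both sexes. We first restate \eqref{eq:BC} in terms of the sizes of supports, and then estimate these sizes.

\subsection{Summing losses and costs}
The first part of the next lemma is the double count of~\cite{GM}, with weights.

\begin{lemma}\label{lem:sum}
We have
\[
 \sum_{v\in V}q_v=\frac12\sum_{(u,r)}t_{u,r}\,\eta_{u,r}
 \qquad\text{and}\qquad
 \sum_{v\in V}c_v\le\frac12\sum_{(u,r)}\tau_r\,\eta_{u,r}.
\]
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:split}, $2q_v$ is the sum of $\eta_{u,r}$ over the occurrences with $v\in S(u,r)$. Summing over $v$ gives the identity. For the costs, the inequality of arithmetic and geometric means and Lemma~\ref{lem:N}(iii) give
\[
 e^{-c_v}=\frac12\sum_{u\in v}\frac{x_vN_{d_u}'(x_v)}{N_{d_u}(x_v)}
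 \ge\exp\Bigl(-\frac12\sum_{u\in v}\sum_{r=1}^{d_u}\tau_r\eta_{u,r}\Bigr).
\]
Take logarithms and sum over $v$.
\end{proof}

\subsection{Entry times}
The \emph{entry time} of an occurrence $(u,r)$ is
\[
 a_{u,r}=\min\{j:[u_r]\in S(u,j)\}.
\]
It is the first rank of $u$ that forces $u_r$ to leave their initial partner. The matching $\mu_{u,r}$ pairs $u_r$ with $u$, and $\mu^-$ does not, so $[u_r]\in S(u,r)$. Hence $1\le a_{u,r}\le r$.

\begin{lemma}\label{lem:waiting}
For every occurrence $(u,j)$,
\[
 \bigl|\{r:j<r\le d_u,\ a_{u,r}\le j\}\bigr|\le t_{u,j}-j-1 .
\]
In particular, $t_{u,j}\ge j+1$.
\end{lemma}
\begin{proof}
The set $S(u,j)$ contains $[u_0]=[u]$ and the labels of $u_1,\dots,u_j$. It also contains the label of $u_r$ for each $r$ counted on the left. These are different people of the same sex, so their labels are different.
\end{proof}

The following lemma is the main structural step.

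\begin{lemma}\label{lem:pair}
If two mates have entry times $a$ and $b$, and their common support has size $t$, then $a+b\le t$.
\end{lemma}
\begin{proof}
Let the mates be $(m,i)$ and $(w,j)$, where $m$ is a man, $a=a_{m,i}$ and $b=a_{w,j}$. If $a=1$, then $a+b\le1+j\le t$ by Lemma~\ref{lem:waiting}. The case $b=1$ is symmetric, so assume $a,b\ge2$.

Put $\mu=\mu_{m,a-1}$ and $\nu=\mu_{w,b-1}$. By the definition of entry times,
\[
 k_m(\mu)=a-1,\quad k_w(\mu)=0,\qquad k_m(\nu)=0,\quad k_w(\nu)=b-1 .
\]
Consider the disjoint sets of people
\[
 X=\{u:k_u(\mu)>k_u(\nu)\},\qquad Y=\{u:k_u(\nu)>k_u(\mu)\}.
\]
For $0\le r\le a-1$ we have $\sgn(k_m(\mu)-r)>\sgn(k_m(\nu)-r)$. Lemma~\ref{lem:sign}, applied to the pair $\{m,m_r\}$, shows that $m_r\in X$. So $X$ contains the $a$ women $m_0,\dots,m_{a-1}$. In the same way, $Y$ contains the $b$ men $w_0,\dots,w_{b-1}$.

If $y\in Y$, then Lemma~\ref{lem:sign}, applied to the pair $\{y,\nu(y)\}$ and the matching $\mu$, shows that $\nu(y)\in Y$. Thus $Y$ also contains at least $b$ women, and $X\cup Y$ contains at least $a+b$ women. Each of them has positive rank in $\mu$ or in $\nu$. Both matchings lie below $\mu_{m,i}=\mu_{w,j}$, so the labels of all these women belong to the common support.
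\end{proof}

\subsection{Proof of the branching criterion}\label{sec:BC}
By Lemma~\ref{lem:sum}, we need the terms $(t_{u,r}-\tau_r)\eta_{u,r}$ to have a nonnegative sum. Some of them may be negative, and we use $B$ to redistribute them. Define the \emph{balance} of an occurrence by
\begin{equation}\label{eq:balance}
 E_{u,r}=(t_{u,r}-\tau_r)\eta_{u,r}-\ind_{r<d_u}\,\beta_r(t_{u,r}-r-1)+B(t_{u,r}/2)-B(r).
\end{equation}

\begin{lemma}\label{lem:transfer}
We have $\sum_{(u,r)}E_{u,r}\le\sum_{(u,r)}(t_{u,r}-\tau_r)\eta_{u,r}$.
\end{lemma}
\begin{proof}
Take two mates, with $a,b,t$ as in Lemma~\ref{lem:pair}. As $B$ is convex and nonincreasing,
\[
 B(a)+B(b)\ge2B\bigl((a+b)/2\bigr)\ge2B(t/2).
\]
Summing over all pairs of mates gives $\sum_{(u,r)}B(t_{u,r}/2)\le\sum_{(u,r)}B(a_{u,r})$. For a fixed person $u$, Lemma~\ref{lem:waiting} and $\beta_j\ge0$ give
\[
 \sum_{r=1}^{d_u}\bigl(B(a_{u,r})-B(r)\bigr)
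 =\sum_{r=1}^{d_u}\ \sum_{j=a_{u,r}}^{r-1}\beta_j
 \le\sum_{j=1}^{d_u-1}\beta_j(t_{u,j}-j-1).
\]
Hence the last three terms of \eqref{eq:balance} have a nonpositive sum over all occurrences.
\end{proof}

Condition (H3) takes care of each occurrence of rank at least four. The lower ranks have to be treated together.

\begin{proposition}\label{prop:low}
The balances of the occurrences of rank at most three have a nonnegative sum.
\end{proposition}

\begin{proof}[\bfseries Proof of Proposition~\ref{prop:BC} assuming Proposition~\ref{prop:low}]
Consider an occurrence $(u,r)$ with $r\ge4$. We have $t_{u,r}\ge r+1$ by Lemma~\ref{lem:waiting}, and $h_r\le\eta_{u,r}\le h_{r-1}$ by Lemma~\ref{lem:N}(ii). Replacing the indicator in \eqref{eq:balance} by one can only lower the balance, so (H3) gives $E_{u,r}\ge0$. Together with Proposition~\ref{prop:low} and Lemmas~\ref{lem:sum} and~\ref{lem:transfer}, this yields
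\[
 2\sum_{v\in V}(q_v-c_v)\ge\sum_{(u,r)}(t_{u,r}-\tau_r)\eta_{u,r}\ge\sum_{(u,r)}E_{u,r}\ge0 .\qedhere
\]
\end{proof}

\section{Small supports and low ranks}\label{sec:small}
This section proves Proposition~\ref{prop:low}. For $r\le3$, the inequality $t_{u,r}\ge\tau_r$ fails only when $r=2$ and $t_{u,2}=3$. Call such an occurrence \emph{deficient}. By Lemma~\ref{lem:waiting}, its mate has rank one or two. We first describe the second possibility.

\begin{lemma}\label{lem:three}
Suppose that $(u,2)$ is deficient and that its mate has rank two. Then $t_{u,1}=3$, and the mate of $(u,1)$ has rank one.
\end{lemma}
\begin{proof}
Put $S=S(u,2)$, and let $K$ be the set of six people in the labels of $S$. By Lemma~\ref{lem:pair}, either $(u,2)$ or its mate has entry time one. Call that occurrence $(p,2)$. Then $S(p,1)$ contains the labels of $p_0,p_1,p_2$, so $S(p,1)=S(p,2)=S$.

The matchings $\nu_1=\mu_{p,1}$ and $\nu_2=\mu_{p,2}$ satisfy $\mu^-<\nu_1<\nu_2$. Both contain every label outside $S$ and no label in $S$. There are only two ways to match the people of $K$ while avoiding $S$, corresponding to the two cyclic permutations of three elements, and they share no pair. Hence $0<k_y(\nu_1)<k_y(\nu_2)$ for every $y\in K$. With $k=k_y(\nu_2)$, \eqref{eq:least} gives $S(y,k)\subseteq S$, so $k\le2$ by Lemma~\ref{lem:waiting}. It follows that everybody in $K$ has rank one in $\nu_1$. In particular, the mate of $(u,1)$ has rank one.

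Moreover, $\mu^-<\mu_{u,1}\le\nu_1$, so $\mu_{u,1}$ uses only pairs of $\mu^-\cup\nu_1$. On $K$ these pairs form a $6$-cycle, which has only two perfect matchings. Thus $\mu_{u,1}=\nu_1$ and $t_{u,1}=3$.
\end{proof}

\begin{proof}[\bfseries Proof of Proposition~\ref{prop:low}]
Write $\beta=\beta_1=\beta_2=\beta_3$. By (H2) and convexity,
\[
 B(t/2)-B(r)\ge\beta(r-t/2)\qquad(r\le3,\ t\ge2).
\]
For an occurrence of rank $r\le3$, put
\[
 g_{u,r}=\eta_{u,r}-\tfrac12\beta-\beta\,\ind_{r<d_u}.
\]
Then $g_{u,r}\ge h_3-\frac32\beta\ge0$. Substituting into \eqref{eq:balance} gives
\begin{align*}
 E_{u,1}&\ge(t_{u,1}-2)g_{u,1},\\
 E_{u,2}&\ge(t_{u,2}-4)g_{u,2}-\beta\,\ind_{d_u\ge3},\\
 E_{u,3}&\ge(t_{u,3}-4)g_{u,3}+\beta .
\end{align*}
The terms $-\beta$ and $+\beta$ appear for the same people and cancel. It remains to prove that
\begin{equation}\label{eq:low}
 \sum_{(u,r):\,r\le3}(t_{u,r}-\tau_r)g_{u,r}\ge0 .
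\end{equation}
A deficient occurrence $(u,2)$ contributes $-g_{u,2}$ to this sum, and all other terms are nonnegative. We assign to each deficient occurrence an occurrence $(w,1)$ with $t_{w,1}=3$, which contributes $g_{w,1}$.

\emph{Case 1. The mate of $(u,2)$ has rank one.}
Let $(w,1)$ be this mate. It has the same support, so $t_{w,1}=3$. The conditions $d_u=2$ and $d_w=1$ are equivalent, since each says that $\{u,w\}\in\mu^+$. Hence $g_{w,1}-g_{u,2}=\eta_{w,1}-\eta_{u,2}$. This is nonnegative, because $\eta_{w,1}\ge h_1\ge\eta_{u,2}$ by Lemma~\ref{lem:N}(ii).

\emph{Case 2. The mate of $(u,2)$ has rank two.}
Take $w=u$. Lemma~\ref{lem:three} gives $t_{u,1}=3$, and Lemma~\ref{lem:N}(iv) gives
\[
 g_{u,1}-g_{u,2}\ge\tfrac14\ln\tfrac{16}7-\beta>h_3-\beta>0 .
\]

The assignment is injective within each case. An occurrence used in Case~1 has a mate of rank two. By Lemma~\ref{lem:three}, an occurrence used in Case~2 has a mate of rank one. So no occurrence is used twice, and \eqref{eq:low} follows.
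\end{proof}

\section{Verifying the weights}\label{sec:weights}
It remains to show that the sequence \eqref{eq:h} is admissible. We specify $B$, check (H3) for $r\ge6$ by one quadratic inequality, and treat $r=4,5$ directly. Put
\[
 B(1)=0.356,\quad B(2)=0.297,\quad B(3)=0.238,\quad B(4)=0.179,\quad
 B(r)=\frac{0.71}r\quad(r=5,6,\dots),
\]
and interpolate linearly between consecutive integers. Then
\[
 \beta_1=\beta_2=\beta_3=0.059,\qquad\beta_4=0.037,\qquad
 \beta_r=\frac{0.71}{r(r+1)}\quad(r\ge5).
\]
These numbers are positive and nonincreasing, so $B$ is decreasing and convex. We have $B(a)\ge0.71/a$ at all integers $a\ge3$. Since $1/a$ is convex, the same holds for all real $a\ge3$. We also use the bounds $0.0891<h_3<0.0892$.

\subsection{The telescoping tail}
\begin{lemma}\label{lem:tail}
Condition {\rm(H3)} holds for $r\ge6$.
\end{lemma}
\begin{proof}
Here $B(r)=(r+1)\beta_r$, and $B(t/2)\ge1.42/t$ because $t\ge7$. So it suffices to show that
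\[
 (\eta-\beta_r)t+\frac{1.42}t\ge\tau_r\eta .
\]
By the inequality of arithmetic and geometric means, this follows from
\begin{equation}\label{eq:disc}
 5.68\,(\eta-\beta_r)\ge(\tau_r\eta)^2,
\end{equation}
which also ensures that $\eta>\beta_r$. Put $y=2r+1\ge13$. Let $z=1+2/y$ if $\eta=h_r$, and $z=1-2/y$ if $\eta=h_{r-1}$. Then
\[
 \tau_r=\frac y{1.44},\qquad\eta=\frac{5.76}{y^2z},\qquad
 \beta_r=\frac{2.84}{y^2-1},\qquad\frac{11}{13}\le z\le\frac{15}{13}.
\]
After multiplication by $y^2z^2/16$, inequality \eqref{eq:disc} reads
\[
 2.0448\,z-1.0082\,\frac{y^2}{y^2-1}\,z^2\ge1 .
\]
Since $y^2/(y^2-1)\le169/168$, the left-hand side is at least $2.0448z-1.015z^2$. This concave function exceeds $1.003$ at $z=11/13$ and exceeds $1.008$ at $z=15/13$. Hence it exceeds one on the whole range.
\end{proof}

\subsection{The remaining ranks}
\begin{lemma}\label{lem:prefix}
Condition {\rm(H3)} holds for $r=4$ and $r=5$.
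\end{lemma}
\begin{proof}
We have
\[
 h_4=\frac{16}{275},\qquad h_5=\frac{144}{3575},\qquad
 \tau_4=\frac{275}{16}-\frac1{h_3}<5.98,\qquad\tau_5=\frac{275}{36}.
\]
Suppose $t\ge2r$. Replacing $t$ by $t+1$ increases the left-hand side of (H3) by at least $h_r$, and the right-hand side by at most $\frac32\beta_r$. Now $h_4>0.058>\frac32\beta_4$ and $h_5>0.04>\frac32\beta_5$. It is therefore enough to check $r+1\le t\le2r$.

These nine cases are listed in Table~\ref{tab:check}. For $r=4$ we replace $\tau_4$ by $5.98$, which only lowers the left-hand side. We then take $\eta=h_{r-1}$ if the coefficient of $\eta$ is negative, and $\eta=h_r$ otherwise. In every row the left-hand side is the larger one.
\end{proof}

\begin{table}[htbp]
\centering\small
\begin{tabular}{rrrrr}
\toprule
$r$&$t$&$B(t/2)$&left-hand side at least&right-hand side at most\\
\midrule
4&5&$0.2675$&$-0.0875$&$-0.0885$\\
4&6&$0.2380$&$0.0011$&$-0.0220$\\
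4&7&$0.2085$&$0.0593$&$0.0445$\\
4&8&$0.1790$&$0.1175$&$0.1110$\\
\midrule
5&6&$0.2380$&$-0.0954$&$-0.0960$\\
5&7&$0.2085$&$-0.0372$&$-0.0428$\\
5&8&$0.1790$&$0.0145$&$0.0104$\\
5&9&$0.1605$&$0.0548$&$0.0525$\\
5&10&$0.1420$&$0.0951$&$0.0947$\\
\bottomrule
\end{tabular}
\caption{The two sides of (H3) for $r=4,5$.}
\label{tab:check}
\end{table}

\begin{proof}[\bfseries Proof of Theorem~\ref{thm:weights}]
The sequence \eqref{eq:h} is positive and strictly decreasing, and it satisfies (H1) by definition. Condition (H2) holds because $B$ is affine on $[1,4]$ and $\frac32\beta_1=0.0885<h_3$. Lemmas~\ref{lem:tail} and~\ref{lem:prefix} give (H3).

The first three terms add up to $\frac14\ln10$, and
\[
 \sum_{r\ge4}h_r=2.88\sum_{r\ge4}\Bigl(\frac1{2r+1}-\frac1{2r+3}\Bigr)=\frac{2.88}9=0.32 .
\]
Finally, $\frac14\ln10+0.32<\frac12\ln6$ is equivalent to $1.28<\ln3.6$, and $\ln3.6=1.2809\ldots$
\end{proof}

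\end{document}
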